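# Computing Heegaard Floer homology: arbitrary grid diagrams and integer coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** Manolescu, Ozsváth and Thurston gave an algorithm that computes Heegaard Floer invariants mod 2 from a sparse grid diagram. We prove their vanishing conjecture, which removes the sparseness hypothesis. By a different method, we prove that the Heegaard Floer homology groups of every closed oriented three-manifold are algorithmically computable over $\mathbb Z$.

## 1. Introduction

Manolescu, Ozsváth and Thurston [MOT, Theorems 1.2 and 1.3] proved that $HF^+$, the completed versions of $HF^-$ and $HF^\infty$, and the mixed invariants of four-manifolds are algorithmically computable over $\mathbb F=\mathbb Z/2$. Their algorithm rests on the link surgery formula [MO], and its input is a *sparse* grid diagram. They stated a conjecture that would make sparseness unnecessary, and they expected a refinement over $\mathbb Z$.

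To my knowledge, theirs is still the strongest general computability result for these groups. The algorithms of [SW] and [LOT] compute $\widehat{HF}$ mod 2. Combinatorial theories with signs exist for links in $S^3$ [MOST] and for the hat version [OSS]. Abouzaid and Manolescu [AM] recently proved naturality over $\mathbb Z$, but did not give an algorithm.

Our first result proves Conjectures 4.1 and 1.1 of [MOT]. The notation is recalled in Section 2.

**Theorem A.** *Let $G$ be a toroidal grid diagram of size $n$, with a set $\mathcal Z$ of $k<n$ free markings marked for destabilization. Then $HP^d(G,\mathcal Z)=0$ for all $d<0$. Consequently $HE^d(G)=0$ for all $d<0$ and every grid $G$ with at least one free marking.*

The vanishing of $HP^d$ was known for $k\le1$, and for sparse diagrams when $d<\min(0,2-k)$ [MOT, Proposition 3.10 and Theorem 4.3].

**Corollary.** *On any grid with at least one free marking, all formal complex structures are homotopic. The algorithms of [MOT] for three-manifolds, mixed invariants and the link surgeries spectral sequence are valid on every such grid.*

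A link of grid number $m$ therefore needs a grid with $(m+1)!$ states, in place of at least $(2m)!$.

**Theorem B.** *There is an algorithm which, given a closed connected oriented three-manifold $Y$ and a Spin$^c$ structure $\mathfrak s$, computes the uncompleted $\mathbb Z[U]$-modules*
$$HF^-(Y,\mathfrak s;\mathbb Z),\quad HF^\infty(Y,\mathfrak s;\mathbb Z),\quad HF^+(Y,\mathfrak s;\mathbb Z),\quad \widehat{HF}(Y,\mathfrak s;\mathbb Z),$$
*and the fully twisted module $\underline{HF}^-(Y,\mathfrak s)$. It does so for each of the $2^{b_1(Y)}$ coherent orientation systems, and it identifies the preferred system of Ozsváth and Szabó.*

The proofs are independent. The proof of Theorem A is combinatorial, and uses a filtration argument in the spirit of [MOT, §5] and [MaS, §3]. For Theorem B we find the holomorphic strips themselves, with their signs, and certify that none is missing. The tools are classical estimates, Newton's method and computable analysis. Theorem B comes with no bound on running time, and I do not treat four-manifold invariants over $\mathbb Z$.

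## 2. Proof of Theorem A

### 2.1. The complex of positive pairs

We recall the definitions of [MOT, §§3.2 and 4.1]. Label each square by its lower left corner $(c,r)\in(\mathbb Z/n)^2$. Thus vertical line $c$ is the left edge of column $c$, and horizontal line $r$ is the bottom edge of row $r$. A *state* has one lattice point on each line. A *domain* from a state $x$ to a state $y$ is an integer function $D$ on squares with
$$D(c,r)+D(c-1,r-1)-D(c-1,r)-D(c,r-1)=1_x(c,r)-1_y(c,r).\tag{1}$$
Its index $\mu(D)$ is the sum, over the points of $x$ and of $y$, of the average of the four adjacent values of $D$. The index is additive, and is nonnegative if $D\ge0$. A row or column has index 2. A rectangle with $m$ points of $x$ in its interior has index $1+2m$.

Let the markings $O_1,\dots,O_k$ of $\mathcal Z$ occupy the squares with lower left corners $p_j=(c_j,r_j)$. Call the columns and vertical lines numbered $c_j$, and the rows and horizontal lines numbered $r_j$, *special*. Call the others *ordinary*. Write $D_j^{NE},D_j^{NW},D_j^{SW},D_j^{SE}$ for the values around $p_j$. The marking $O_j$ is in the northeast square.

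An *enhanced domain* is a triple $(D,\epsilon,\rho)$, where $D$ ends at a state $y$ containing every $p_j$, $\epsilon\in\{0,1\}^k$, and $\rho\in\mathbb Z^k$. Put $f_j=D_j^{NE}-\rho_j$. Its index is
$$I=\mu(D)-\sum_j(\epsilon_j+2f_j).$$
It is *positive* if $D\ge0$ and, for all $j$,
$$\rho_j\ge0,\qquad D_j^{NW}\ge f_j,\qquad D_j^{SW}\ge f_j+\epsilon_j-1,\qquad D_j^{SE}\ge f_j+\epsilon_j.\tag{2}$$
Enhanced domains with the same $x,y,\epsilon,\rho$ are *equivalent* if they differ by an integer combination of the following:

- special rows and special columns;
- the column minus the row through a free marking;
- the sum of the columns minus the sum of the rows of a link component.

The complex $CP^*(G,\mathcal Z)$ has as an $\mathbb F$-basis the classes with a positive representative, graded by $I$. Its cohomology is $HP^*(G,\mathcal Z)$. The differential has three kinds of terms.

1. Precompose with an empty rectangle $R$, and add $R_j^{NE}$ to each $\rho_j$.
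2. Postcompose with an empty rectangle of the destabilized grid. This is a rectangle of $G$ with its sides on ordinary lines.
3. Change some $\epsilon_j$ from 0 to 1, and either increase $\rho_j$ by one or add row $r_j-1$ to $D$. In the latter case, increase $\rho_l$ by one if that row contains $O_l$.

The complex is finite dimensional in each degree. Indeed, given $x,y,\epsilon$, the index determines the sum of the $\rho_j$ and the multiplicities at the other $O$ markings. These multiplicities in turn determine the total multiplicity at the $X$ markings. All these numbers are nonnegative, and together they determine the class [MOT, Lemma 3.8].

### 2.2. A normal form and a filtration

A *horizontal band* is an ordinary row together with the maximal run of special rows directly above it. A *vertical band* is an ordinary column together with the maximal run of special columns directly to its right. Since $k<n$, the bands of either kind partition the torus. Let $H_j$ be the union of row $r_j$ and the rows above it in its band.

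Put $w_j=D_j^{SE}-f_j-\epsilon_j$. Call an enhanced domain *normal* if $w_j=0$ and $D_j^{NW}=D_j^{NE}$ for all $j$.

**Lemma 2.1.** *An enhanced domain can be made normal in a unique way by adding integer multiples of special rows and columns. On ordinary columns the result is $D+\sum w_jH_j$. A class is positive if and only if $\rho\ge0$ and it has a normal representative that is nonnegative on ordinary columns.*

*Proof.* Adding $H_j$ lowers $w_j$ by one. It changes neither the other $w_l$ nor any difference $D_l^{NE}-D_l^{NW}$. Similarly, adding column $c_j$ and the columns to its right in its band changes only $D_j^{NE}-D_j^{NW}$, by one. This proves the first two statements. It also proves "only if", since $w_j\ge0$ for a positive representative.

Conversely, let $D$ be normal and nonnegative on ordinary columns. The jump $D(c_j,r)-D(c_j-1,r)$ vanishes at $r=r_j$. By (1), as $r$ increases it stays 0 until we pass the point of $x$ on that line, and then stays 1 until we return to $p_j$. So $D$ is nondecreasing from left to right in each vertical band, and $D\ge0$.

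The second and fourth inequalities in (2) follow from normality and $\rho_j\ge0$. The third follows from (1) at $p_j$, which gives $D_j^{SW}\ge D_j^{SE}-1$. ∎

Let $h(r)$ be the height of the band containing row $r$. For a normal enhanced domain, set
$$\mathcal F=\sum_j(\epsilon_j+\rho_j)+\sum_{c\text{ ordinary}}\ \sum_r\frac{D(c,r)}{h(r)}.$$
Two normal representatives of one class differ by a combination of terms of the form (vertical band) minus (horizontal band). Every band contributes $n-k$ to the double sum. So $\mathcal F$ depends only on the class.

Terms of types 2 and 3 preserve normality and strictly increase $\mathcal F$. For a term of type 1, the new value of $w_j$ is $R_j^{SE}$. On ordinary columns its normal form is therefore $D+R+\sum R_j^{SE}H_j$. Such a term does not decrease $\mathcal F$. It preserves $\mathcal F$ exactly when $R$ avoids the ordinary columns and all the squares $(c_j,r_j)$ and $(c_j,r_j-1)$. Call an empty rectangle with this property *allowed*.

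It suffices to prove that the associated graded complex has no cohomology in negative degrees.

Let $\mathcal C$ be the complex spanned by all states, whose differential precomposes with allowed rectangles. Its differential squares to zero by the usual argument, since no annulus is a union of allowed rectangles. A *component* of a complex with a basis will mean the summand spanned by a connected component of the graph of its differential.

Start with a positive normal representative, add or subtract an allowed rectangle at its initial state, and restore normality. This changes neither $y,\epsilon,\rho$ nor the values on ordinary columns. By Lemma 2.1 the result is positive. Moreover, a normal domain is determined by these data and its initial state: the difference of two such domains is a combination of special columns, and so vanishes by uniqueness of the normal form.

Consequently, taking initial states identifies each component of the associated graded complex with a whole component of $\mathcal C$.

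### 2.3. Cancellation

Call a state $x$ *critical* if, for every $j$, its point on horizontal line $r_j$ is either $p_j$, or lies to the right of $p_j$ with only special columns in between.

**Lemma 2.2.** *Give a component of $\mathcal C$ a grading in which the differential has degree one. Then its cohomology is supported in the degrees of its critical states.*

*Proof.* Removing the interiors of the ordinary columns leaves $n-k$ vertical strips, possibly of width zero. Each allowed rectangle lies in one strip and preserves the set of heights of the points in that strip. By the Künneth formula, it suffices to treat one strip.

Number its columns $1,\dots,m$ and its vertical lines $1,\dots,m+1$. Let $r_1,\dots,r_m$ be the corresponding special heights. For a set $T$ of $m+1$ heights, we have a complex $C(T;r_1,\dots,r_m)$ spanned by the orderings $(x_1,\dots,x_{m+1})$ of $T$. An empty rectangle is allowed if its closed arc of heights avoids $r_j$ for every column $j$ that it covers. A state is critical if
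$$r_j\in\{x_j,\dots,x_{m+1}\}\quad\text{for all }j.\tag{3}$$

We use induction on $m$. The case $m=0$ is trivial.

Order the heights linearly by cutting the circle at $r_1$. An allowed rectangle covering column 1 avoids $r_1$, so it changes $x_1$ monotonically. Hence $x_1$ defines a filtration. Its graded pieces are sums of components of $C(T\setminus\{x_1\};r_2,\dots,r_m)$. By induction, the cohomology is supported in the degrees of states that satisfy (3) for $j\ge2$. If $r_1\in T$, these states are critical, and we are done.

Suppose $r_1\notin T$. We show that the component is acyclic. If $m=1$, exactly one of the two arcs between the elements of $T$ avoids $r_1$, so the two states cancel. If $m\ge2$, filter by $x_{m+1}$ instead, cutting the circle at $r_m$. The graded pieces are sums of components of $C(T\setminus\{x_{m+1}\};r_1,\dots,r_{m-1})$. They have no critical states, because $r_1\notin T$. By induction they are acyclic. ∎

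**Lemma 2.3.** *A positive class whose initial state is critical has $I\ge0$.*

*Proof.* Take a positive normal representative $D$ from $x$ to $y$. Put $\eta_j=0$ if $p_j\in x$, and $\eta_j=1$ otherwise. Define
$$\nu(D)=\mu(D)-2\sum_jD_j^{NE}.$$
Then $\nu$ is additive, vanishes on special rows and columns, and satisfies $I=\nu(D)+\sum(2\rho_j-\epsilon_j)$.

Consider one strip, numbered as above. Its heights are $r_1,\dots,r_m$ and one further height $z$. By (3), $x_i\in\{z,r_1,\dots,r_i\}$ for $i\le m$. Let $j\le m$ be least with $x_j\ne r_j$, if there is one. Then $x_j=z$, and $x_l=r_j$ for some $l>j$. Inductively, $x_i=r_i$ for $j<i<l$.

Let $R$ be the rectangle with lower left corner $(j,z)$ and upper right corner $(l,r_j)$. It goes from $x$ to a critical state for which $\sum\eta_i$ is smaller by one. It misses $O_j$. For $j<i<l$, it contains $O_i$ exactly when it contains $(i,x_i)$ in its interior. Hence $\nu(R)=1$.

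Subtracting $\sum\eta_j$ such rectangles from $D$ leaves a domain $D'$ between two states that both contain every $p_j$. By (1), the jump of $D'$ across each special line is constant. After adding special rows and columns, $D'$ is therefore constant on each intersection of a horizontal and a vertical band. These constants form a domain $\tau$ in the destabilized grid. They are the values of $D$ where ordinary rows meet ordinary columns, so $\tau\ge0$. Each $p_j$ contributes twice the value at $O_j$ to $\mu(D')$, so $\nu(D')=\mu(\tau)$. Thus
$$I=\mu(\tau)+\sum_j(2\rho_j+\eta_j-\epsilon_j).\tag{4}$$

For a horizontal band $B$, put $m_B=\min_c\tau(c,B)\ge0$. Subtracting $m_B$ copies of each row $B$ from $\tau$ leaves a nonnegative domain. Hence $\mu(\tau)\ge2\sum m_B$.

By normality, $D(c,r_j)-D(c,r_j-1)=\rho_j-\epsilon_j$ at $c=c_j$. Since $x$ is critical, (1) shows that this jump is $\rho_j+\eta_j-\epsilon_j$ in every ordinary column. Choose an ordinary column that attains $m_B$. Nonnegativity of $D$ in that column, in the top row of $B$, gives
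$$m_B+\sum_{r_j\in B}(\rho_j+\eta_j-\epsilon_j)\ge0.$$
Substituting in (4) gives $I\ge\sum_Bm_B+\sum_j\rho_j\ge0$. ∎

Lemmas 2.2 and 2.3 prove that $HP^d(G,\mathcal Z)=0$ for $d<0$. By [MOT, §4.2], the complex defining $HE^*(G)$ is a direct sum of such complexes for reductions of $G$, with variables of degree 2 adjoined. A free marking of $G$ ensures $k<n$ in each summand. This proves Theorem A.

For the Corollary, [MOT, Lemma 4.8] says that all formal complex structures are homotopic if $HE^{1-k}(G;k)=0$ for every $k\ge2$. By [MOT, Lemma 4.9], homotopic structures give homotopy equivalent surgery complexes. The proofs of [MOT, Theorems 1.2, 1.3 and 4.10] use sparseness only to obtain this vanishing. ∎

## 3. The setting for Theorem B

### 3.1. Floer data

Fix a strongly $\mathfrak s$-admissible diagram $(\Sigma,\boldsymbol\alpha,\boldsymbol\beta,z)$ of genus $g\ge3$ whose regions are discs. We require the set $X$ of generators representing $\mathfrak s$ to be nonempty. Such a diagram is obtained from any other by stabilizations and isotopies [OS1, §5]. The conditions are decidable, so we can find one by search.

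Classes in $\pi_2(x,y)$ correspond to domains, and $\Pi=\pi_2(x,x)\cong\mathbb Z[\Sigma]\oplus H^1(Y)$. The Maslov index $\mu$ is additive and computable [L]. It is even on $\Pi$, and $\mu([\Sigma])=2$.

Strong admissibility says that no nonzero element of $\Pi$ of index zero is nonnegative. By linear programming duality, we can assign positive integer areas to the regions so that every element of $\Pi$ of index zero has area zero. Then $\mathrm{Area}=\kappa\mu$ on $\Pi$, where $\kappa=\mathrm{Area}(\Sigma)/2$. The number $E(x,y)=\mathrm{Area}(\phi)+\kappa(1-\mu(\phi))$ is independent of $\phi\in\pi_2(x,y)$, and
$$\mu(\phi)\le1\iff\mathrm{Area}(\phi)\le E(x,y),\tag{5}$$
with equality on one side exactly when there is equality on the other.

Tile $\Sigma$ by unit squares dual to $\boldsymbol\alpha\cup\boldsymbol\beta$. This gives a complex structure, and a metric that is flat near the curves, in which the curves are geodesics meeting at right angles. Let $M=\mathrm{Sym}^g(\Sigma)$, with complex structure $J_0$ and Heegaard tori $L_0,L_1$. Give $M$ a metric that is the flat product metric near the tori.

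Choose an area form on $\Sigma$ realizing the assigned areas. The pushforward of the product form to $M$ has continuous local potentials $h_i$. By Perutz [P, §7], following Varouchas, there is a continuous function $\chi$, vanishing near the tori, such that the $h_i+\chi$ are smooth potentials of a Kähler form $\omega$. For any such $\chi$ the tori are Lagrangian and $\omega(\phi)=\mathrm{Area}(\phi)$. In particular:

> Spheres, discs with boundary on one torus, and Whitney discs all have integer area.

Let $V$ be the disjoint union of small closed balls about the points of $L_0\cap L_1$ and a small neighbourhood of $\{z\}\times\mathrm{Sym}^{g-1}(\Sigma)$. We use paths $J=(J_t)$ of $\omega$-tame almost complex structures that equal $J_0$ on $V$. Put $S=\mathbb R\times[0,1]$. A *strip* is a finite-area solution $u:S\to M$ of
$$\partial_su+J_t(u)\partial_tu=0,\qquad u(s,j)\in L_j\quad(j=0,1).\tag{6}$$

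We use the following standard facts [FHS, IS, McS, Oh].

- Continuous $W^{1,2}$ solutions are smooth, and isolated singularities of finite area are removable.
- Strips converge exponentially to points of $L_0\cap L_1$.
- For generic $J$, all strips are regular. The usual proof applies because a strip contained in $V$ has area zero.
- By monotonicity, the Floer complex for generic $J$ is independent of $J$ up to homotopy equivalence. It computes Heegaard Floer homology [P].

Call $J$ *good* if all strips of index at most one between elements of $X$ are regular. Then every nonconstant strip between elements of $X$ has positive index. Bubbles have index at least two, so Gromov compactness shows that goodness is an open condition and that the signed counts are locally constant on the set of good $J$. This set is also dense. It therefore suffices to find one good $J$ and compute its counts.

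### 3.2. Computability

We use the standard notions of computable analysis [W, Pa]. A smooth function is *computable* if it and its derivatives can be approximated to any requested accuracy, uniformly on compact sets. An *effectively open* set is a computably enumerable union of basic balls. Equivalently, membership can be verified from a sufficiently accurate approximation. A compact set is *effectively compact* if its finite covers by basic balls can be enumerated. We need three facts.

- **(C1)** The maps between two compact boxes that have a given computable modulus of continuity form an effectively compact set. Countable products of uniformly effectively compact sets are effectively compact.
- **(C2)** Removing an effectively open set from an effectively compact set leaves an effectively compact set.
- **(C3)** Given a computable list of effectively open sets, one can search for a finite subcover of an effectively compact set. The search halts exactly when the sets cover it.

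All the data of §3.1, and an embedding $M\subset\mathbb R^q$, can be chosen computably from the diagram. Only $\omega$ needs comment. Take a partition of unity $\psi_j$ and a cutoff $b$ that is 1 near the diagonal and 0 near the tori. Put $\chi_0=-b\sum\psi_jh_j$. Near the diagonal, $h_i+\chi_0=\sum\psi_j(h_i-h_j)$, and the differences $h_i-h_j$ are pluriharmonic. So $h_i+\chi_0$ is smooth and computable. Now search a dense list of computable smooth functions $f$ vanishing near the tori, until the form with potentials $h_i+\chi_0+f$ is verified to be positive. Perutz's theorem guarantees success.

The Cayley transform identifies our paths $J$ with an open convex set in a linear space of sections. So we can list a dense sequence of computable paths.

In Sections 4 and 5, $J$ is any path on this list. **It is not assumed to be good.** The letters $C$ and $\gamma\le1$ denote positive constants computable from the data.

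## 4. Effective compactness

For a strip $u$ and $W\subset S$, write $\mathrm{ar}(W)=\int_Wu^*\omega$. Taming gives $|du|^2\le C\,u^*\omega$. Let $B_r(p)$ denote a ball in $S$.

**Lemma 4.1.** *Every strip satisfies the following.*

(a) *If $r\le1$, $\mathrm{ar}(B_r(p))\le\frac12$ and $|p'-p|\le r/8$, then*
$$|u(p')-u(p)|\le C\,\mathrm{ar}(B_r(p))^{1/2}\,(|p'-p|/r)^\gamma.$$

(b) *If $\mathrm{ar}([s_-,s_+]\times[0,1])\le\frac12$, where infinite endpoints are allowed, then some $x\in L_0\cap L_1$ satisfies*
$$|u(s,t)-x|\le Ce^{-\gamma\min(s-s_-,\,s_+-s)}\qquad(s_-\le s\le s_+).$$

*Proof.* Let $W$ be a disc, a half-disc centred on $\partial S$, or a rectangle $[s',s'']\times[0,1]$, and suppose $\mathrm{ar}(W)\le\frac12$. Let $\ell$ be the length of the image of its relative boundary in $S$. We claim that
$$\mathrm{ar}(W)\le C\ell^2.\tag{7}$$
Use a fixed finite atlas in which the tori are linear. If $\ell$ is below a computable threshold, cone off each boundary curve in a chart. A loop is coned to one of its points, and an arc with both ends on one torus to an endpoint. An arc from $L_0$ to $L_1$ is coned to the intersection point within distance $C\ell$. The cones have total absolute area at most $C\ell^2<\frac12$. The capped map has integer area, which must therefore be zero. This proves (7) for small $\ell$. For larger $\ell$, enlarge $C$.

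Let $a(\rho)$ be the area of such a disc or half-disc of radius $\rho$. By (7) and Cauchy–Schwarz, $a\le C\rho a'$. So $\rho^{-2\gamma}a(\rho)$ is nondecreasing, for a computable $\gamma$. When a disc meets $\partial S$, enclose it in a half-disc of twice the radius. We obtain
$$\mathrm{ar}(B_\rho(p'))\le C(\rho/r)^{2\gamma}\mathrm{ar}(B_r(p))$$
for $p'\in B_{r/4}(p)$ and $\rho\le r/4$. Morrey's Dirichlet growth lemma, whose constant is explicit, gives (a).

For (b), put $d=\min(s-s_-,s_+-s)$. For $\rho\le d$, let $a(\rho)$ be the area of $[s-\rho,s+\rho]\times[0,1]$. Now (7) gives $a\le Ca'$. So if $d\ge1$, then $a(1)\le Ce^{-2\gamma d}$, after decreasing $\gamma$. By (a), the path $u(s,\cdot)$ has diameter at most $Ce^{-\gamma d}$. By transversality of the tori, it lies within $Ce^{-\gamma d}$ of an intersection point. By continuity, this point is independent of $s$ on the interval where $d$ exceeds a computable constant. Elsewhere the estimate holds after enlarging $C$. ∎

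**Lemma 4.2.** *Let $u$ be a nonconstant strip of area at most $E$. There is a set $P\subset S$ of at most $4E$ points with the following properties.*

(a) *The vertical lines through $P$ cut $S$ into pieces of area at most $\frac12$.*

(b) *The map $\min(1,\mathrm{dist}(\cdot,P))\,u:S\to\mathbb R^q$ is $\gamma$-Hölder with constant $C$.*

*Proof.* Put $r(p)=\sup\{r:\mathrm{ar}(B_r(p))\le\frac12\}$. Since $u$ has area at least one, this function is finite, positive, continuous and proper. Choose points successively. At each step, minimize $r(p)$ among the points whose open ball $B_{r(p)}(p)$ misses the balls already chosen. Each ball has area $\frac12$, so the process stops after at most $2E$ steps.

For any $p$, the first chosen ball that meets $B_{r(p)}(p)$ has radius at most $r(p)$. Hence $\mathrm{dist}(p,P)\le2r(p)$. Add at most $2E$ further points to arrange (a). Lemma 4.1(a) and the boundedness of $M$ give
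$$|u(p')-u(p)|\le C\big(|p'-p|/\min(1,\mathrm{dist}(p,P))\big)^\gamma$$
for all $p\notin P$ and all $p'$. This implies (b). ∎

Let $\bar S=[-\infty,\infty]\times[0,1]$.

**Proposition 4.3.** *There is a procedure that takes $J$ and distinct $x,y\in X$ as input, and halts if $J$ is good. Whenever it halts, it outputs an effectively compact set $\mathcal M\subset C(\bar S,M)$. This set consists of strips from $x$ to $y$ of index at most one, and contains a translate of every such strip.*

*Proof.* Put $E=E(x,y)$. If $E<1$, output the empty set. Otherwise put $N=\lceil4E\rceil$.

*Step 1: a space that allows breaking and punctures.* Consider data consisting of gaps $b_1,\dots,b_{N-1}\in[0,\infty]$, heights $t_1,\dots,t_N\in[0,1]$, and labels $x_1,\dots,x_{N-1}\in L_0\cap L_1$. Set $b_0=b_N=\infty$, $x_0=x$ and $x_N=y$.

The gaps and heights describe $N$ points $(s_i,t_i)$ with $s_{i+1}-s_i=b_i$. Let $P_i\subset S$ consist of those points $(s_j-s_i,t_j)$ whose first coordinate is finite. The function $\rho_i=\min(1,\mathrm{dist}(\cdot,P_i))$ depends continuously and computably on the data.

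Add to the data bounded maps $f_i:S\to\mathbb R^q$ satisfying the Hölder bound of Lemma 4.2, with the topology of locally uniform convergence. Their values are required to lie in a fixed box containing $M$ and the origin. By (C1), all these data form an effectively compact space. Put $v_i=f_i/\rho_i$ off $P_i$. Let $\mathcal K$ be the subset defined by the following conditions.

1. Each $v_i$ maps to $M$ and satisfies the boundary conditions. If $b_i<\infty$, then $v_{i+1}(s,t)=v_i(s+b_i,t)$.
2. We have $|v_i(s,t)-x_i|\le Ce^{-\gamma s}$ for $0<s<b_i/2$, and $|v_i(-s,t)-x_{i-1}|\le Ce^{-\gamma s}$ for $0<s<b_{i-1}/2$.
3. Off $P_i$, the map $v_i$ has a weak derivative with $\|dv_i\|_{L^2}^2\le CE$, and it solves (6).
4. The areas of the $v_i$ on the sets $(-b_{i-1}/2,b_i/2)\times[0,1]$ sum to at most $E$.

We check that the complement of $\mathcal K$ is effectively open. A failure of condition 1 or 2 is visible at a single point. A failure of the $L^2$ bound is witnessed by a smooth test field.

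Given that bound, we can compute $\int c\cdot dv_i$ for any given continuous field $c$ with compact support in the interior of $S\setminus P_i$. To do so, approximate $c$ by a smooth field $c'$ and integrate by parts. The error is at most $\|c-c'\|_{L^2}\sqrt{CE}$. Equation (6) is linear in $dv_i$ with continuous coefficients, so a failure of its weak form is detectable.

Finally, extend the quadratic form $\omega(\cdot,J_t\cdot)$ to a positive definite form $Q$ on $\mathbb R^q$. The area of a solution $v$ on an open set is
$$\sup_\psi\int\big(2Q(\partial_sv,\psi)-Q(\psi,\psi)\big),\tag{8}$$
where $\psi$ runs over test fields supported in that set. So strict lower bounds on area can be verified, and a failure of condition 4 is detectable. By (C2), $\mathcal K$ is effectively compact.

*Step 2: the elements of $\mathcal K$.* Let $u$ be a strip from $x$ to $y$ of index at most one. Order the points of Lemma 4.2 by their $s$-coordinates, repeating points to reach $N$, and put $v_i=u(\cdot+s_i,\cdot)$. By (5) and Lemmas 4.1 and 4.2, this gives an element of $\mathcal K$.

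Conversely, in any element of $\mathcal K$ each $v_i$ extends to a smooth strip. Indices joined by finite gaps give translates of the same strip. By condition 2, these strips form a chain from $x$ to $y$. By condition 4 and (5), its total index is at most one. If $J$ is good, exactly one strip in the chain is nonconstant. It has index one and area exactly $E$.

*Step 3: a modulus of continuity.* For $n\ge1$, let $\mathcal W_n$ consist of the set $\{|s|\ge n\}$ and the closed balls of radius $2/n$ about the points of $(\frac1n\mathbb Z)^2\cap([-2n,2n]\times[0,1])$. Call $v_i$ *$n$-spread* if, for every $W\in\mathcal W_n$, its area outside $W$ exceeds $E-\frac12$. By (8), this is an effectively open condition on $\mathcal K$.

A strip of area $E$ is $n$-spread for large $n$. So if $J$ is good, these open sets cover $\mathcal K$ as $i$ and $n$ vary. Search for a finite subcover.

Suppose the search halts. Then every strip from $x$ to $y$ of index at most one has a translate that is $n$-spread for one of finitely many known $n$. This translate has area less than $\frac12$ on $\{|s|\ge n\}$ and on every ball of radius $1/n$. Lemma 4.1 gives a computable modulus of continuity on $\bar S$ that is valid for all these translates.

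Let $\mathcal M$ be the set of maps with this modulus and limits $x,y$ that satisfy the $L^2$ bound, solve (6), and have area at most $E$. It is effectively compact by the argument of Step 1. ∎

## 5. Certifying strips and their signs

### 5.1. An explicit orientation system

Choose computable orthonormal framings $\tau_j$ of $L_j$ such that, in flat coordinates near each $x\in X$, both are constant and
$$\tau_1=i\tau_0\,\mathrm{diag}((-1)^{k_x},1,\dots,1),\qquad k_x\in\{0,1\}.$$
To obtain them, start with product framings and rotate $\tau_1$ near each $x$. The number $k_x$ records the local intersection sign, so $\mu(\phi)\equiv k_x-k_y\pmod2$.

Put $\Lambda_k=\pi\,\mathrm{diag}(k+\frac12,\frac12,\dots,\frac12)$. Let $k\equiv k_x$ and $l\equiv k_y\pmod 2$. A *$(k,l)$-frame* along a Whitney disc $u$ from $x$ to $y$ is a complex trivialization $e$ of $u^*TM$ that equals $\tau_j$ along $t=j$, and tends to $\tau_0e^{i\Lambda_kt}$ at $-\infty$ and $\tau_0e^{i\Lambda_lt}$ at $+\infty$. Such a frame exists exactly when $k-l=\mu(u)$. It is unique up to homotopy, since $\pi_2(GL_g(\mathbb C))=0$.

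In this frame the linearized operator is
$$\partial_s+i\partial_t+A(s,t),\qquad A(-\infty,t)=-\Lambda_k,\quad A(+\infty,t)=-\Lambda_l.$$
It acts on $\mathbb C^g$-valued functions that are real on $\partial S$. For fixed $(k,l)$ these operators form a convex set, so an orientation of one determinant line orients them all. Gluing of these orientations is associative [FH].

Let $D_k$ be the operator with $A=-\Lambda_k$ for $s<0$ and $A=-\Lambda_{k-1}$ for $s>0$. Expand $\xi=\sum_{m\in\mathbb Z}c_m(s)e^{-i\pi mt}$, with $c_m(s)\in\mathbb R^g$. On the $m$-th mode, $D_k$ is $d/ds+\pi m+A$. Thus $D_k$ is surjective, and its kernel is spanned by
$$\zeta_k=e^{-\pi|s|/2}e^{-i\pi kt}(1,0,\dots,0).$$
Orient $\det D_k$ by $\zeta_k$. These choices for the pairs $(k,k-1)$ extend uniquely to orientations for all pairs $(k,l)$ that are compatible with gluing.

Multiplying a frame by $\mathrm{diag}(e^{2\pi it},1,\dots,1)$ replaces $(k,l)$ by $(k+2,l+2)$. This commutes with gluing and takes $\zeta_k$ to $\zeta_{k+2}$, so it preserves all the orientations. We have therefore oriented the determinant line over every class of Whitney discs, compatibly with gluing. Call this system $\mathfrak o$. A regular strip of index one has sign $+1$ if $\partial_su$ is positively oriented, and $-1$ otherwise.

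### 5.2. Certificates

**Proposition 5.1.** *Given $J,x,y$, one can enumerate triples $(u,\varepsilon,\sigma)$ with these properties:*

- *$u$ is a regular strip of index one from $x$ to $y$, computable in the sup norm;*
- *$\varepsilon>0$, and every strip from $x$ to $y$ within sup distance $\varepsilon$ of $u$ is a translate of $u$;*
- *$\sigma$ is the sign of $u$ for $\mathfrak o$.*

*Every regular strip of index one from $x$ to $y$ has a translate on the list.*

*Proof.* We may assume $k_x\ne k_y$. Put $k=k_x$. A *candidate* is a smooth Whitney disc $u_0$ from $x$ to $y$ with a $(k,k-1)$-frame $e$, both independent of $s$ near each end. We can list computable candidates that approximate every candidate in $C^\infty$. For this, use rational polynomial approximations in an ambient Euclidean space, corrected by cutoffs and tubular neighbourhood projections. Run the following test on all of them in parallel.

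*The chart.* Put $\Phi(p,\xi)=\exp_{u_0(p)}(e(p)\xi)$ for $|\xi|<r_0$, with $r_0$ computable and small. The tori are totally geodesic, so the boundary condition becomes $\xi\in\mathbb R^g$. Equation (6) becomes
$$F(\xi)=\partial_s\xi+\mathcal I(p,\xi)\partial_t\xi+\mathcal G(p,\xi)=0.$$
The coefficients are smooth and computable, and $\mathcal I(p,0)=i$. For large $|s|$, $F$ is the linear operator $D_k$.

Let $H^m_{\mathbb R}$ be the Sobolev space with real boundary values. In dimension two, $H^2\cdot H^1\subset H^1$. So $F$ is a computable $C^2$ map from a ball in $H^2_{\mathbb R}$ to $H^1$. The radius $r_0$ and a bound for $d^2F$ can be computed from the sup norms of finitely many derivatives of $u_0,e,e^{-1}$.

Put $D=dF(0)$ and $\lambda(\xi)=\langle\xi,\zeta_k\rangle_{L^2}$. Write $\tilde F=(F,\lambda)$, $\tilde D=(D,\lambda)$ and $\tilde D_k=(D_k,\lambda)$.

*Invertibility.* The operator $\tilde D_k:H^1_{\mathbb R}\to L^2\oplus\mathbb R$ is invertible. On the $m$-th mode its inverse has an explicit exponential kernel, and has norm $O(1/|m|)$ as an operator on $L^2$. The difference $D-D_k$ is multiplication by a bounded matrix with compact support.

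Write $\tilde D\tilde D_k^{-1}=1+T$. Keeping only the modes $|m|\le n$ changes $T$ by an explicitly bounded $O(1/n)$ in norm. What remains is a Hilbert–Schmidt operator whose kernel is computable in $L^2$. Hence, in a fixed computable orthonormal basis, we can approximate $T$ in norm to any accuracy by finite rational matrices $T'$.

The operator $1+T$ is invertible exactly when some approximation satisfies $\|T-T'\|\,\|(1+T')^{-1}\|<1$. Wait until this is verified. We can then compute $\|(1+T)^{-1}\|$, and the Leray–Schauder sign
$$\sigma_0=\mathrm{sign}\det(1+T').$$
This bounds $\tilde D^{-1}:L^2\oplus\mathbb R\to H^1_{\mathbb R}$. Differentiation in $s$ preserves the boundary condition, and the equation expresses $\partial_t\xi$ through $\partial_s\xi$. So we also obtain a bound from $H^1\oplus\mathbb R$ to $H^2_{\mathbb R}$. Let $\beta$ bound both norms.

*Existence.* Compute $\delta>0$, depending only on $\beta$, $r_0$ and the coefficient bounds, small enough for the estimates below. Accept the candidate if $\|F(0)\|_{H^1}<\delta^2$ is verified. The map $\xi\mapsto\xi-\tilde D^{-1}\tilde F(\xi)$ is then a contraction of the $H^2$ ball of radius $2\beta\delta^2$. Its fixed point $\xi_*$ is computable, and $\|\xi_*\|_\infty<\delta$. Put $u=\Phi(\xi_*)$.

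*Uniqueness.* Suppose a strip from $x$ to $y$ has coordinate $\xi$, with $\|\xi\|_\infty\le\delta$ and $\lambda(\xi)=0$. Then $\eta=\xi-\xi_*$ lies in $H^1_{\mathbb R}$ and satisfies
$$\partial_s\eta+\mathcal I(\xi)\partial_t\eta+(\mathcal I(\xi)-\mathcal I(\xi_*))\partial_t\xi_*+\mathcal G(\xi)-\mathcal G(\xi_*)=0.$$
Using $H^1\subset L^4$ for the third term, we get
$$\|D\eta\|_{L^2}\le C(\delta+\|\xi_*\|_{H^2})\|\eta\|_{H^1}.$$
Since $\lambda(\eta)=0$, this forces $\eta=0$ when $\delta$ is small.

*Regularity and sign.* For small $\delta$, the operator $d\tilde F(\theta\xi_*)$ is invertible for all $\theta\in[0,1]$. So $u$ is regular of index one, and $\lambda(\partial_su)\ne0$, where $\partial_su$ is expressed in the chart.

Transport the orientation from $D_k$ linearly to $D$, and then along $dF(\theta\xi_*)$. Adjoining $\lambda$ identifies the determinant lines with those of the augmented operators. When an augmented operator is invertible, its canonical orientation corresponds to the kernel vectors with $\lambda>0$. The first path changes the canonical orientation by the Leray–Schauder sign $\sigma_0$, and the second preserves it. Therefore
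$$\sigma=\sigma_0\cdot\mathrm{sign}\,\lambda(\partial_su),$$
which is computable.

*The radius $\varepsilon$.* Search for a rational $h>0$ such that all translates of $u$ by at most $h$ have coordinates of sup norm less than $\delta$, and $\lambda$ has opposite signs on the translates by $\pm h$. Such an $h$ exists because $\lambda(\partial_su)\ne0$. Since $\zeta_k\in L^1$, these strict inequalities persist within a computable sup distance $\varepsilon$ of $u$. By the intermediate value theorem, any strip from $x$ to $y$ within that distance has a translate with $\lambda=0$. By uniqueness, that translate is $u$.

*Completeness.* Let $v$ be a regular strip of index one. Choose a $(k,k-1)$-frame along $v$ that has the standard form in flat coordinates near the ends. Perturbing the frame near an interior point where $\partial_sv\ne0$, arrange that $\lambda(\partial_sv)\ne0$. The augmented linearization at $v$ is then invertible.

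Cut $v$ off further and further along its ends, and approximate the results by listed candidates. By exponential decay, $\|F(0)\|_{H^1}\to0$, and the linearizations converge in norm. The coefficient bounds and $\beta$ stay bounded, so $\delta$ stays bounded below. These candidates are therefore eventually accepted. In their charts, a translate of $v$ by an amount tending to zero has $\lambda=0$, and its coordinate tends to zero in the sup norm. By uniqueness, this translate is eventually the certified strip. ∎

## 6. Proof of Theorem B

Run the following on all the listed paths $J$ in parallel. For each pair of distinct $x,y\in X$:

1. Run Proposition 4.3 to obtain $\mathcal M$.
2. Enumerate the triples $(u,\varepsilon,\sigma)$ of Proposition 5.1. Search for a finite cover of $\mathcal M$ by the $\varepsilon$-balls about rational translates of these strips.

Stop when one $J$ has completed both steps for all pairs. We need not consider $x=y$, since a class in $\Pi$ of index at most one has nonpositive area.

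**Termination.** Some listed $J$ is good. For that $J$, step 1 halts, and every element of $\mathcal M$ is a regular strip of index one. The balls in step 2 then cover $\mathcal M$, so that search halts by (C3).

**Correctness.** For the $J$ on which we stop, every nonconstant strip of index at most one is a translate of one of finitely many certified strips. In particular, this $J$ is good.

Duplicates can be removed. For two certified strips $u,u'$, the number $\inf_h\|u(\cdot+h,\cdot)-u'\|_\infty$ is either zero or at least the radius attached to $u'$. Since $x\ne y$, the distance exceeds $|x-y|/2$ outside a computable bounded range of $h$. So we can decide which case holds.

The multiplicities of the domain of a strip are intersection numbers, and can be read from a sufficiently fine piecewise linear approximation. We thus know the signed count in every class of index one. These counts give the fully twisted complex $\underline{CF}^-$ for $\mathfrak o$ as a finite free complex over $\mathbb Z[H^1(Y)][U]$.

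**Other orientation systems.** Two systems compatible with gluing differ, up to changing the signs of generators, by a character $\Pi\to\{\pm1\}$. The coherent systems of [OS1, Definition 3.11] also satisfy a normalization on $[\Sigma]$. If $\mathfrak o$ does not satisfy it, multiply $\mathfrak o$ by
$$\phi\longmapsto(-1)^{(\mu(\phi)-k_x+k_y)/2}\qquad(\phi\in\pi_2(x,y)).$$
This function is multiplicative, equals $-1$ on $[\Sigma]$, and equals $(-1)^{k_y}$ on classes of index one. It changes the sign of the differential on one of the two parity summands, so it changes neither cycles nor boundaries. The homology for every coherent system is therefore obtained from our complex by a substitution $e^h\mapsto\chi(h)e^h$, where $\chi:H^1(Y)\to\{\pm1\}$ is a character.

By [OS2, Theorem 10.12], the preferred system is the one for which $\underline{HF}^\infty\cong\mathbb Z[U,U^{-1}]$, with each $e^h$ acting by a power of $U$. A finite free complex over the regular ring $\mathbb Q[\Pi]$ has nonzero homology after specialization at a closed point exactly when that point lies in the support of its homology. So the preferred $\chi$ is the unique one for which setting $U=1$ and $e^h=\chi(h)$ gives nonzero rational homology. This is a finite check.

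**The groups.** Gröbner bases over $\mathbb Z$ give finite presentations of $\underline{HF}^-$, $HF^-$, $HF^\infty$ and $\widehat{HF}$. If $\mathfrak s$ is torsion, $HF^+$ is computed degree by degree from $CF^\infty/CF^-$. It vanishes below a known degree and agrees with $HF^\infty$ above a known degree. If $\mathfrak s$ is not torsion, $HF^+$ is finitely generated [OS2, §5], so a power of $U$ kills it. The map $HF^\infty\to HF^+$ is then zero, and $HF^+\cong\ker(HF^-\to HF^\infty)$, which is computable. ∎

## References

[AM] M. Abouzaid, C. Manolescu, *Canonical orientations in Heegaard Floer theory*, arXiv:2510.20062.

[FH] A. Floer, H. Hofer, *Coherent orientations for periodic orbit problems in symplectic geometry*, Math. Z. 212 (1993).

[FHS] A. Floer, H. Hofer, D. Salamon, *Transversality in elliptic Morse theory for the symplectic action*, Duke Math. J. 80 (1995).

[IS] S. Ivashkovich, V. Shevchishin, *Gromov compactness theorem for J-complex curves with boundary*, Int. Math. Res. Not. (2000).

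[L] R. Lipshitz, *A cylindrical reformulation of Heegaard Floer homology*, Geom. Topol. 10 (2006).

[LOT] R. Lipshitz, P. Ozsváth, D. Thurston, *Computing $\widehat{HF}$ by factoring mapping classes*, Geom. Topol. 18 (2014).

[MaS] C. Manolescu, S. Sarkar, *A knot Floer stable homotopy type*, arXiv:2108.13566.

[McS] D. McDuff, D. Salamon, *J-holomorphic Curves and Symplectic Topology*, 2nd ed., AMS, 2012.

[MO] C. Manolescu, P. Ozsváth, *Heegaard Floer homology and integer surgeries on links*, arXiv:1011.1317.

[MOST] C. Manolescu, P. Ozsváth, Z. Szabó, D. Thurston, *On combinatorial link Floer homology*, Geom. Topol. 11 (2007).

[MOT] C. Manolescu, P. Ozsváth, D. Thurston, *Grid diagrams and Heegaard Floer invariants*, arXiv:0910.0078.

[Oh] Y.-G. Oh, *Floer cohomology of Lagrangian intersections and pseudo-holomorphic disks I*, Comm. Pure Appl. Math. 46 (1993).

[OS1] P. Ozsváth, Z. Szabó, *Holomorphic disks and topological invariants for closed three-manifolds*, Ann. of Math. 159 (2004).

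[OS2] P. Ozsváth, Z. Szabó, *Holomorphic disks and three-manifold invariants: properties and applications*, Ann. of Math. 159 (2004).

[OSS] P. Ozsváth, A. Stipsicz, Z. Szabó, *Combinatorial Heegaard Floer homology and sign assignments*, Topology Appl. 166 (2014).

[P] T. Perutz, *Hamiltonian handleslides for Heegaard Floer homology*, arXiv:0801.0564.

[Pa] A. Pauly, *On the topological aspects of the theory of represented spaces*, Computability 5 (2016).

[SW] S. Sarkar, J. Wang, *An algorithm for computing some Heegaard Floer homologies*, Ann. of Math. 171 (2010).

[W] K. Weihrauch, *Computable Analysis*, Springer, 2000.
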